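# Rounding rectangles at price 4/3: improved approximation for two-dimensional bin packing

Claude

*Autonomous unpublished manuscript*

## Abstract

Since 2014, the best asymptotic approximation ratio for packing rectangles into unit squares has been $1+\ln\frac32+\eta\approx1.406$, due to Bansal and Khan. We give a randomized polynomial-time algorithm that uses
$$\left(1+\ln\tfrac43+\eta\right)\mathrm{OPT}+\operatorname{polylog}N$$
bins in expectation, where $N$ is the largest denominator in the input and $1+\ln\frac43<1.288$. The same algorithm has asymptotic ratio below $1.391$ with an additive constant independent of $N$. The main new tool shows that the rectangles of a packing can be rounded up to few sizes at the cost of a factor $4/3$ in the number of bins. This factor is optimal.

## 1. Introduction

In two-dimensional bin packing, we are given a set $I$ of rectangular *items* with rational sides in $(0,1]$. They must be packed, axis-parallel and with disjoint interiors, into the minimum number $\mathrm{OPT}$ of unit squares.

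Dell'Arriva, de Oliveira Silva and Miyazawa [DSM] obtain approximation schemes for broad classes of polygons, assuming that the objects can be rounded to few representatives at negligible cost. As they note, already fat rectangles admit no asymptotic approximation scheme unless P = NP [BCKS, CC]. We determine what rounding costs for rectangles, and use the answer to improve the approximation of the classical problem.

**Previous results.** Up to an arbitrarily small additive term, the asymptotic ratio has developed as follows.

| Ratio | Source |
|---|---|
| $2.125$ | Chung, Garey and Johnson [CGJ] |
| $1.692$ | Caprara [Cap] |
| $1.526$ | Bansal, Caprara and Sviridenko [BCS] |
| $1.5$ | Jansen and Prädel [JP] |
| $1+\ln\frac32<1.406$ | Bansal and Khan [BK] |

The last bound is still the best known; see, for example, [DBP]. It rests on the factor-$3/2$ rounding of [JP]. Bansal and Khan showed that rounding to constantly many sizes must lose a factor $4/3$. They also made a conjecture on guillotine packings that would give approximation ratio $4/3$; see [KS].

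**New results.**

**Theorem 1.** For every fixed $\eta>0$ there is a randomized algorithm, running in time polynomial in the binary input length, whose expected number of bins is at most each of

- **(a)** $\left(1+\ln\frac43+\eta\right)\mathrm{OPT}+(\log_2N)^{O_\eta(1)}$, where $N\ge4$ bounds the denominators of the item sides;
- **(b)** $\left(1+\ln\frac{65}{44}+\eta\right)\mathrm{OPT}+O_\eta(1)$.

Here $1+\ln\frac43=1.2876\ldots$ and $1+\ln\frac{65}{44}=1.3901\ldots$

Part (a) gives an asymptotic ratio below $4/3$ whenever $\log N=\mathrm{OPT}^{o(1)}$. This includes the regime of the known hardness reductions, where $N$ is polynomial in $\mathrm{OPT}$. Part (b) improves on [BK] with no condition on the input. We do not prove the ratio in (a) with an additive term independent of $N$.

**Method and credit.** Linear grouping [FL] rounds the width of a rectangle almost for free, provided its height has room to grow, and vice versa. We process the rectangles of a bin starting from one corner, so that each rounded rectangle leaves room for later ones. We show that every rectangle survives at least three of the four corner sweeps. Section 3 proves this, and Section 4 proves a weaker bound that does not depend on precision.

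Section 5 reduces arbitrary items to boundedly many boxes per bin, using ideas from [KR, BCJPS, KS]. Section 6 turns a rounding factor $\rho$ into the ratio $1+\ln\rho$. It follows the Round-and-Approx principle [BCS, BK], in the iterative form of Kulik, Mnich and Shachnai [KMS].

**Results used without proof.** The *configuration LP* of an item set $S$ has a variable $x_C\ge0$ for each nonempty $C\subseteq S$ that fits in a bin. It minimizes $\sum_Cx_C$ subject to $\sum_{C\ni i}x_C\ge1$ for all $i\in S$.

- **(LP)** [BCJPS] For fixed $\eta>0$, one can compute in polynomial time a feasible solution of value at most $(1+\eta)\mathrm{OPT}(S)+O_\eta(1)$, together with packings of the configurations it uses.
- **(NFDH)** [CGJT] Items of total area $A$ can be packed into at most $4A+3$ bins in polynomial time. Items of width at most $\varepsilon w$, height at most $\varepsilon h$ and total area at most $(1-\varepsilon)^2wh$ fit in a $w\times h$ rectangle.

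We write the proof for fixed orientations. If $90^\circ$ rotations are allowed, use the corresponding version of (LP), as in [BK], and fix the orientations of an optimal packing in the analysis. Nothing else changes.

## 2. The rounding theorem

Fix an integer $k$. A *layout* is a packing in the unit square of at most $k$ rectangles, labelled $1,2,\dots$, with all sides at least $1/k$. Rectangle $i$ is $[\ell_i,r_i]\times[b_i,t_i]$, with width $w_i$ and height $h_i$. Two rectangles *$x$-overlap* if their open $x$-ranges meet, and similarly for $y$.

Layouts are *alike* if they have the same labels and the same order relations among their $x$-coordinates and among their $y$-coordinates. This relation has $O_k(1)$ equivalence classes.

Suppose a family of alike layouts is partitioned into *classes*. A *type* is a pair (class, label). Its width and height are the largest width and the largest height of that label in that class. Its *demand* is the size of the class. A *fractional packing* gives nonnegative weights to multisets of types that fit in a bin, so that all demands are covered.

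**Theorem 2.** Let $\mathcal B$ be a family of $m$ alike layouts and let $\varepsilon>0$. In each of the following cases, $\mathcal B$ can be partitioned into classes whose types have a fractional packing of weight at most $(\rho+\varepsilon)m$.

- **(a)** $\rho=4/3$, with $(\Lambda+2)^{O_{k,\varepsilon}(1)}$ classes. Here $\Lambda$ is a positive integer such that any two distinct coordinates occurring in $\mathcal B$ differ by at least $2^{-\Lambda}$.
- **(b)** $\rho=65/44$, with $O_{k,\varepsilon}(1)$ classes.

**The factor $4/3$ is optimal**, even with $o(m)$ sizes (compare [BK]). For $j=1,\dots,m$, put $a_j=\frac35+\frac j{20m}$. Two copies each of $a_j\times(1-a_j)$ and $(1-a_j)\times a_j$ fit in one bin as a pinwheel. Enlarge these $4m$ rectangles to $G$ sizes.

Each rectangle in a bin contains a point of $\{\frac13,\frac23\}^2$ in its interior, so a bin holds at most four. If it holds four, the two rows and two columns give $\sum(w+h)\le4$, so none of the four was enlarged. At most $2G$ rectangles are not enlarged. Hence at least $(4m-G/2)/3$ bins are needed.

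### Valuations and linear grouping

A *valuation* is a function $f:(0,1]^2\to[0,1]$, nondecreasing in both arguments, whose sum over any multiset of rectangles that fits in a bin is at most $1$. For a layout $\beta$, let $p_i(\beta)$ be the value of $f$ at the type of its rectangle $i$.

It suffices to choose the classes so that every valuation satisfies
$$\sum_{\beta\in\mathcal B}\sum_i p_i(\beta)\le(\rho+\varepsilon)m. \tag{1}$$
Indeed, let $y$ be a dual solution of the fractional packing LP. Define $f(w,h)$ as the largest $y_\tau$ over types $\tau$ that fit in $w\times h$, or as $0$ if there are none. Then $f$ is a valuation, and (1) bounds the dual objective.

Both parts of the theorem use partitions $\mathcal P_0,\mathcal Q_1,\mathcal P_1,\dots,\mathcal Q_R,\mathcal P_R$ of $\mathcal B$, each refining the previous one. They do not depend on $f$. The classes are the parts of $\mathcal P_R$.

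We always obtain $\mathcal P_u$ from $\mathcal Q_u$ as follows, using an integer parameter $L$. For each part $C$ and label $i$, sort $C$ by $w_i$ and cut it into at most $L$ consecutive blocks of size at most $\lceil|C|/L\rceil$. Do the same for $h_i$. Take the common refinement of all these partitions. This multiplies the number of parts by at most $L^{2k}$.

For a given layout $\beta$, let
$$W_0\supseteq C_1\supseteq W_1\supseteq\dots\supseteq C_R\supseteq W_R$$
be the parts containing it, with $C_u\in\mathcal Q_u$ and $W_u\in\mathcal P_u$. Define two rectangle sizes
$$V_{u,i}=\Big(\min_{W_u}w_i,\ \max_{C_u}h_i\Big),\qquad H_{u,i}=\Big(\max_{C_u}w_i,\ \min_{W_u}h_i\Big).$$

**Lemma 3.** For every valuation there are numbers $\omega(\beta)\ge0$ with $\sum_\beta\omega(\beta)\le4kRm/L$ such that, for all $\beta,u,i$,
$$f(V_{u,i})\ge p_i(\beta)-\omega(\beta)\quad\text{and}\quad f(H_{u,i})\ge p_i(\beta)-\omega(\beta).$$

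*Proof.* Fix $u$, $i$ and $C\in\mathcal Q_u$, and put $h^*=\max_Ch_i$. If $\beta$ lies in a $w_i$-block whose extreme widths are $w^-\le w^+$, then
$$p_i(\beta)-f(V_{u,i})\le f(w^+,h^*)-f(w^-,h^*).$$
The right sides are nonnegative and sum to at most $1$ over the blocks. They vanish if $|C|\le L$. Otherwise each block has at most $2|C|/L$ members. So their sum over $\beta\in C$ is at most $2|C|/L$.

Treat $H_{u,i}$ symmetrically, and let $\omega(\beta)$ be the sum of these error terms over all $u$, $i$ and both sides. ∎

## 3. Four sweeps: proof of Theorem 2(a)

We use a standard ordering fact, familiar from sequence pairs [MFNK].

**Lemma 4.** The rectangles of a layout can be ordered so that, whenever $i$ precedes $j$, we have $r_i\le\ell_j$ or $t_i\le b_j$.

*Proof.* Call a rectangle *exposed* if no rectangle that $x$-overlaps it lies above it. Let $j$ be an exposed rectangle with the largest left edge. We claim that $j$ can be last; induction then finishes the proof.

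Otherwise, choose $i\ne j$ with $r_i>\ell_j$ and $t_i>b_j$, with $t_i$ as large as possible. Since $j$ is exposed, $i$ does not $x$-overlap $j$, so $\ell_i\ge r_j$. By the choice of $j$, rectangle $i$ is not exposed. A rectangle that $x$-overlaps $i$ and lies above it contradicts the choice of $i$. ∎

**The partitions.** Put $\mathcal P_0=\{\mathcal B\}$, $R=k4^k$ and $L=\lceil6kR/\varepsilon\rceil$. Write $\langle x\rangle=2^{\lfloor\log_2x\rfloor}$ for $x>0$, and $\langle0\rangle=0$.

For a layout in $W\in\mathcal P_{u-1}$, the left, right, lower and upper *margins* of label $i$ in round $u$ are
$$\langle\ell_i-\min_W\ell_i\rangle,\quad\langle\max_Wr_i-r_i\rangle,\quad\langle b_i-\min_Wb_i\rangle,\quad\langle\max_Wt_i-t_i\rangle.$$
Obtain $\mathcal Q_u$ by splitting each $W$ according to all margins of all labels. A margin takes at most $\Lambda+2$ values. So there are at most $\big((\Lambda+2)^{4k}L^{2k}\big)^R$ classes, as required.

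Fix a valuation and a layout $\beta$. In round $u$, say that label $i$ *points left* if its left margin is at least its right margin, and *points right* otherwise. Define pointing *down* and *up* in the same way. Thus each label points to one of the four corners.

**Slots.** Define the slot of label $i$ in round $u$ by
$$Z_{u,i}=\Big[\min_{W_{u-1}}\ell_i,\ \min_{W_u}r_i\Big]\times\Big[\min_{W_{u-1}}b_i,\ \min_{W_u}t_i\Big]\subseteq[0,1]^2.$$

*Claim. If $i$ points down in round $u$, then $V_{u,i}$ fits in $Z_{u,i}$. If it points left, then $H_{u,i}$ fits in $Z_{u,i}$.*

By symmetry it suffices to prove the first statement. The layout attaining $\min_{W_u}r_i$ shows that the slot has width at least $\min_{W_u}w_i$.

Let $D\ge D'$ be the lower and upper margins of $i$, which are common to all layouts in $C_u$. Each such layout has $b_i\ge\min_{W_{u-1}}b_i+D$. The values of $t_i$ on $C_u$ differ by at most $D'$, so each such layout also has $t_i\le\min_{W_u}t_i+D'$. Hence
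$$\max_{C_u}h_i\le\min_{W_u}t_i-\min_{W_{u-1}}b_i+D'-D,$$
which is at most the height of the slot. This proves the claim.

**The sweeps.** Since $R=k4^k$, there are rounds $u_1<\dots<u_k$ throughout which each label of $\beta$ keeps pointing to the same corner. Order the labels $i_1,i_2,\dots$ as in Lemma 4, and give $i_a$ the slot $Z_{u_a,i_a}$.

These slots have disjoint interiors. To see this, let $a<c$, so that $W_{u_c-1}\subseteq W_{u_a}$. If $r_{i_a}\le\ell_{i_c}$ holds in $\beta$, it holds in all the layouts, because they are alike. Therefore
$$\min_{W_{u_a}}r_{i_a}\le\min_{W_{u_c-1}}r_{i_a}\le\min_{W_{u_c-1}}\ell_{i_c}.$$
The case $t_{i_a}\le b_{i_c}$ is the same.

By the claim and Lemma 3, the slot of label $i$ holds a rectangle of value at least $p_i(\beta)-\omega(\beta)$, unless $i$ points to the upper right corner. Since $f$ is a valuation,
$$\sum_{i\text{ not pointing to the upper right}}\big(p_i(\beta)-\omega(\beta)\big)\le1.$$

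Reflecting the argument, with the same rounds $u_1,\dots,u_k$, gives this inequality for each of the other three corners. Every label occurs in exactly three of the four inequalities. Thus
$$\sum_ip_i(\beta)\le\tfrac43+k\,\omega(\beta).$$
Summing over $\beta$ gives $(\frac43+k\varepsilon)m$. Replacing $\varepsilon$ by $\varepsilon/k$ proves (1). ∎

## 4. Arbitrary precision: proof of Theorem 2(b)

Let $0<\gamma\le1/(10k)$ be a small constant. Choose $\mathcal P_0$, with $O_{k,\gamma}(1)$ parts, so that within each part:

- corresponding sides differ by at most $\gamma/k$;
- the integers $\lfloor1/w_i\rfloor$ and $\lfloor1/h_i\rfloor$ are constant.

Put $R=k$ and $\mathcal Q_u=\mathcal P_{u-1}$. Fix a valuation and a layout $\beta$, and write $p_i=p_i(\beta)$ and $M=1+k^2\omega(\beta)$. We prove that
$$\sum_ip_i\le\frac{1+\sigma}{1/2+\sigma}\,M,\qquad\text{where }\sigma=\frac{23}{42}-4\gamma. \tag{2}$$
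The fraction exceeds $4/3$ and tends to $65/44$ as $\gamma\to0$. So (1) follows by taking $\gamma$ small and $L$ large. Removing rectangles to create slack and restacking them goes back to [JP].

A *vertical path* is a sequence of rectangles of $\beta$, each $x$-overlapping the previous one and lying above it. It is *tight* if all its vertical gaps are less than $\gamma$, including the gaps to the floor and the ceiling. In a tight path, only the first rectangle is within $\gamma$ of the floor, and only the last is within $\gamma$ of the ceiling.

A *V-pair* is a tight vertical path with two rectangles. Define horizontal paths and *H-pairs* symmetrically. Three pairwise overlapping intervals have a common point, and $1-3\gamma+1/k>1$. Hence:

> $(*)$ No third rectangle $x$-overlaps both members of a V-pair.

**Lemma 5.** Let $U$ be a set of labels. Suppose that every tight vertical path within $U$ has at most two rectangles, and that all V-pairs within $U$ contain a common rectangle $c$. Then $\sum_{i\in U}p_i\le M$. The same holds for horizontal paths.

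*Proof.* Order $U$ so that it ends with $c$ followed by the partners of $c$ in V-pairs. If there are no V-pairs, use any order and ignore $c$. Give the $u$-th label $i$ the size $H_{u,i}$ if $i=c$, and $V_{u,i}$ otherwise. By Lemma 3, it suffices to pack these new rectangles in one bin.

Consider a subset of $U$ with pairwise disjoint open $x$-ranges. If it avoids $c$, its new widths are at most its widths in $\beta$. If it contains $c$, all its other members precede $c$. Let $u$ be the position of $c$, and take the layout of $C_u$ maximizing $w_c$. This layout belongs to every earlier $W_{u'}$, so it bounds all the new widths of the subset. In both cases the total new width is at most $1$.

Now consider a vertical path within $U$. If it is not tight, its total new height is at most $1-\gamma+k\cdot\gamma/k=1$. A single rectangle has new height at most $1$. For a V-pair $\{c,j\}$ with $j$ in position $u$, both new heights are bounded by the heights in the layout of $C_u$ maximizing $h_j$, so they sum to at most $1$.

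Place each rectangle at the $x$-coordinate given by the largest total new width of a subset as above lying entirely to its left. Take its $y$-coordinate to be the largest total new height preceding it on a vertical path within $U$. Any two rectangles either have disjoint open $x$-ranges or form a vertical path, so this is a packing. ∎

### Case 1: there are no two disjoint V-pairs

The V-pairs are then pairwise intersecting edges of a bipartite graph, between lower and upper members. So, if there are any, they have a common member.

Put $\kappa_i=\lfloor1/h_i\rfloor$ and $e_i=\kappa_ih_i$. Then $e_i>\kappa_i/(\kappa_i+1)\ge\frac12$.

For the rectangles crossing a horizontal line, we can pack $\kappa_i\le k$ copies of each $V_{1,i}$ in side-by-side columns. So these rectangles satisfy $\sum\kappa_ip_i\le M$. Averaging over the line gives
$$\sum_ie_ip_i\le M. \tag{3}$$

Call a tight vertical path *long* if it has at least three rectangles. We claim that every long path satisfies
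$$\sum_{i\text{ on the path}}\left(e_i-\tfrac12\right)\ge\sigma. \tag{4}$$
At most one rectangle on the path has $\kappa_i=1$, and at most two have $\kappa_i\le2$. With four or more rectangles, the sum is therefore at least $0+\frac16+\frac14+\frac14>\sigma$. With three rectangles, none having $\kappa_i=1$, it is at least $\frac16+\frac16+\frac14>\sigma$.

In the remaining case there are three rectangles, and the two shorter ones have total height below $\frac12$. Their values of $\kappa$ are then at least $(2,6)$ or at least $(3,4)$. Consequently
$$\sum e_i=\sum h_i+\sum(\kappa_i-1)h_i\ge1-4\gamma+\min\left\{\tfrac13+\tfrac57,\ \tfrac12+\tfrac35\right\}=\tfrac{43}{21}-4\gamma.$$
Subtracting $\frac32$ proves (4).

Give rectangle $i$ the length $s_i=(e_i-\frac12)/\sigma$. If $i$ lies on a long path, let $d_i$ be the least total length preceding $i$ on such a path. Along any long path:

- the first rectangle has $d_i=0$;
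- the last has $d_i+s_i\ge1$, by (4);
- consecutive rectangles $i,j$ satisfy $d_j\le d_i+s_i$.

The last point follows by splicing paths at $i$. The spliced path is long because $(i,j)$ is not a V-pair. Thus the intervals $[d_i,d_i+s_i)$ along the path cover $[0,1)$.

Choose $\theta\in[0,1)$ uniformly, and delete every rectangle whose interval contains $\theta$. No long path survives, so Lemma 5 applies to the rest. Rectangle $i$ is deleted with probability at most $s_i$, whence $\sum_i(1-s_i)p_i\le M$. Multiplying this by $\sigma$ and adding (3) gives (2).

The same argument applies if there are no two disjoint H-pairs.

### Case 2: there are two disjoint V-pairs and two disjoint H-pairs

**Step 1: each of the two V-pairs shares a rectangle with each of the two H-pairs.** Suppose instead that the V-pair $\{v,v'\}$ is disjoint from the H-pair $(c,d)$, where $c$ is left of $d$.

By $(*)$, the common $x$-range of $v$ and $v'$ lies in one of the three horizontal gaps of $(c,d)$. All widths are at least $1/k$, so it lies in the middle gap. One of $v,v'$ extends to the left of this gap and the other to the right, and together their $x$-ranges cover it.

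If the second V-pair also avoided $c$ and $d$, its common $x$-range would lie in the same gap, contradicting $(*)$. So it contains $c$ or $d$. Symmetrically, the second H-pair contains $v$ or $v'$.

After reflecting and renaming, the second V-pair is $\{c,g\}$ and $v$ extends to the left. Thus
$$r_c\le\ell_{v'}<r_v\le\ell_d<r_c+\gamma.$$
Since $v$ $x$-overlaps $c$, by $(*)$ it does not $x$-overlap $g$. Hence $r_g\le\ell_v<r_c-\gamma$. So $v$ has $g$ on its left and $d$ on its right, and belongs to no H-pair.

The second H-pair is therefore $(c',v')$, with $c'\ne c$, $\ell_{c'}<\gamma$ and $r_{c'}>r_c-\gamma$. Then $c'\ne g$, and $c'$ $x$-overlaps both $c$ and $g$. This contradicts $(*)$.

**Step 2: the four corners.** The four pairs thus involve exactly four rectangles. Each is within $\gamma$ of both walls at some corner, and no two can share a corner. Call them $\mathrm{SW},\mathrm{SE},\mathrm{NW},\mathrm{NE}$.

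The V-pairs cannot be the two diagonals, since that would give
$$\ell_{\rm NE}<r_{\rm SW}\le\ell_{\rm SE}<r_{\rm NW}\le\ell_{\rm NE}.$$
So they are $(\mathrm{SW},\mathrm{NW})$ and $(\mathrm{SE},\mathrm{NE})$. Likewise, the H-pairs are $(\mathrm{SW},\mathrm{SE})$ and $(\mathrm{NW},\mathrm{NE})$. By reflection, assume $r_{\rm SW}\ge r_{\rm NW}$.

Let $j$ be any other rectangle. By $(*)$,
$$\ell_j\ge r_{\rm NW}>\ell_{\rm NE}-\gamma,\qquad r_j\le\max(\ell_{\rm SE},\ell_{\rm NE})<r_{\rm SW}+\gamma.$$
So $j$ $x$-overlaps SW and NE, and hence, by $(*)$, neither NW nor SE. It lies above SW and below NE, so it $y$-overlaps neither of them. It is at distance at least $1/k$ from every wall.

It follows that a tight vertical path through a non-corner rectangle contains both SW and NE. A tight horizontal path through a non-corner rectangle contains both NW and SE.

**Step 3: deleting a corner.** Delete SW or NE. All remaining tight vertical paths then use only the other three corner rectangles, and they are V-pairs with a common member. Lemma 5 applies. After deleting NW or SE, its horizontal version applies.

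Adding the four inequalities gives $3\sum_ip_i\le4M$, which implies (2). This completes the proof of Theorem 2. ∎

## 5. From items to layouts

Fix $0<\varepsilon\le\frac14$. A *box* is a $w\times h$ rectangle with a set of assigned items. It has one of four kinds, and the *loads* of its items must sum to at most $1$.

| Kind | Items allowed | Load of an item $w'\times h'$ |
|---|---|---|
| single | $w'=w$, $h'=h$ | $1$ |
| wide stack | $w'\le w$, $h'\le\varepsilon h$ | $h'/h$ |
| tall stack | $w'\le\varepsilon w$, $h'\le h$ | $w'/w$ |
| small | $w'\le\varepsilon w$, $h'\le\varepsilon h$ | $w'h'/(wh)$ |

**Lemma 6.** There is an integer $k=k(\varepsilon)$ with the following property. The items of any packed bin, except for a set of area $O(\varepsilon)$, can be assigned to boxes that form a layout with parameter $k$. Every load is at most $k$ times the item's area. Every box side is an item side or a rational with denominator at most $k$.

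*Proof.* We use thresholds $\delta$ and $\mu=\mu(\varepsilon,\delta)<\delta$. Below, *bounded* means bounded in terms of $\varepsilon$ and $\delta$ only. We take $\mu$ so small that its product with each bounded quantity that occurs is at most $\varepsilon$.

Put $\delta_0=\frac12$ and $\delta_{j+1}=\mu(\varepsilon,\delta_j)$. For some $j<\lceil2/\varepsilon\rceil$, the items with a side in $(\delta_{j+1},\delta_j]$ have area at most $\varepsilon$. Discard them and set $\delta=\delta_j$. Each remaining item is of one of four sorts:

- *big*: both sides exceed $\delta$;
- *wide*: width above $\delta$ and height at most $\mu$;
- *tall*: height above $\delta$ and width at most $\mu$;
- *small*: both sides at most $\mu$.

Set the small items aside until Step 5.

**Step 1: few lengths.** Pile up the wide items in order of decreasing width. The pile has height at most $1/\delta$. Slice it horizontally into *layers* of height $\varepsilon$, the last possibly shorter. Discard the first layer. Round the widths in each later layer up to that layer's maximum, and move its pieces into the places in the bin held by the preceding layer, slicing further as needed. Treat the tall items symmetrically.

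We now have a packing of big items, wide pieces and tall pieces, with boundedly many layers. The occupied area has not increased.

**Step 2: few $x$-coordinates.** Call big items and wide pieces *broad*. Let $\Sigma$ be the set of all sums, at most $1$, of widths of broad objects, allowing repetitions and including $0$. Its size is bounded. Put $\zeta=\varepsilon/|\Sigma|$, and discard every tall piece whose left edge lies in $[s,s+\zeta)$ for some $s\in\Sigma$. This loses area $O(\varepsilon)$.

Let $s(x)$ be the largest element of $\Sigma$ not exceeding $x$, and put
$$\varphi(x)=x-\zeta(1-x),\qquad F(x)=\max\{s(x),\varphi(x)\}.$$
Move each object horizontally. A tall piece with left edge $x$ moves to $\varphi(x)$. A broad object with left edge $x$ moves to
$$\max\big\{s(x),\ \zeta\delta\lceil\varphi(x)/(\zeta\delta)\rceil\big\}.$$

An object that occupied $[x,x+w]$ now lies within $[F(x),F(x+w)]$. For a tall piece, this holds because $\varphi(x)\ge x-\zeta\ge s(x)$ and $\varphi(x)+w\le\varphi(x+w)$. For a broad object, it holds because $s(x)+w\le s(x+w)$ and $\varphi(x)+\zeta\delta+w\le\varphi(x+w)$.

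Since $F$ is nondecreasing, with $F(0)=0$ and $F(1)=1$, we still have a packing. The vertical edges of broad objects now lie on boundedly many lines.

**Step 3: regions.** Discard the tall pieces crossed by these lines. The lines divide the bin into strips, and a broad object meeting the interior of a strip spans it. In each strip, call a gap left by the broad objects a *tall region* if it contains a tall piece. Such gaps have height above $\delta$, so their number is bounded.

Draw horizontal lines through the top and bottom edges of all tall regions and big items, and discard the wide pieces they cross. These lines divide the space outside the tall regions and big items into boundedly many rectangular *wide regions*. Each remaining wide piece lies in one of them. This step loses area $O(\varepsilon)$.

**Step 4: stacks.** Cut a wide region into horizontal slabs at all top and bottom edges of its pieces. Each slab contains at most $1/\delta$ pieces, so it realizes one of boundedly many multisets of layers. Reorder the slabs so that equal multisets are adjacent. Within each slab, push the pieces to the left in a fixed order of layers.

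The region now consists of boundedly many empty rectangles and *stacks*, each stack filled by pieces of one layer. Treat the tall regions symmetrically. The empty rectangles have total area at least that of the small items.

Let $k_0$ bound the total number of stacks, empty rectangles and big items, and put $K=\lceil k_0/\varepsilon\rceil$. Round down to multiples of $1/K$ the heights of wide stacks, the widths of tall stacks, and both sides of empty rectangles. Drop those that become degenerate. This loses area at most $2\varepsilon$.

**Step 5: whole items.** Each big item is a single box. Discard the boundedly many items that were split between layers, each of area at most $\mu$.

Fill the stacks of each wide layer greedily with the whole items of that layer, wasting at most $\mu$ of height per stack. The items left over have total height at most this waste plus the height that the layer lost in Steps 2–4. Over all layers, their area is $O(\varepsilon)$. Do the same for tall layers. Assign the small items greedily, by area, to the empty rectangles, wasting at most $\mu^2$ in each.

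Since $\mu\le\varepsilon/K$, all boxes are valid. Their sides are at least $\min\{\delta,1/K\}$, and each load is at most $\max\{1/\delta,K\}^2$ times the item's area. Only finitely many values of $\delta$ can occur, so a single $k(\varepsilon)$ works. ∎

We can now bound the cost of packing any subset of the input. Let $m=\mathrm{OPT}(I)\ge1$, and write $x_+=\max(x,0)$.

**Proposition 7.** Let either $\rho=\frac43$ and $G=(\log_2N)^{O_\varepsilon(1)}$, or $\rho=\frac{65}{44}$ and $G=O_\varepsilon(1)$. There are at most $G$ nonnegative additive set functions $\lambda_\tau$ on $I$, and numbers $n_\tau\ge\lambda_\tau(I)$, with the following properties. Every set $C$ that fits in one bin has $\lambda_\tau(C)\le k$. For all $S\subseteq I$ and $q\in[0,1]$,
$$\mathrm{OPT}(S)\le\rho qm+O(\varepsilon)m+2\sum_\tau\big(\lambda_\tau(S)-qn_\tau\big)_++O(G).$$

*Proof.* Apply Lemma 6 to each bin of an optimal packing. Push the boxes to the left and then down, so that every coordinate is a sum of at most $k$ box sides. Distinct coordinates then differ by at least $\max(N,k)^{-2k}$.

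Divide the layouts into $O_\varepsilon(1)$ families of alike layouts in which equal labels have equal kinds. Apply Theorem 2 to each family. This produces at most $G$ types $\tau$, with demands $n_\tau$.

Let $\lambda_\tau(S)$ be the total load of the items of $S$ assigned to boxes of type $\tau$. The bounds on $\lambda_\tau(I)$ and $\lambda_\tau(C)$ follow from Lemma 6.

These items of $S$ fit into at most
$$\frac{\lambda_\tau(S)}{1-2\varepsilon}+1\le\frac{qn_\tau}{1-2\varepsilon}+2\big(\lambda_\tau(S)-qn_\tau\big)_++1$$
rectangles of the size of $\tau$. For single boxes this is immediate, and for stacks it follows by next fit. For small boxes, form groups greedily up to relative area $(1-\varepsilon)^2$ and use (NFDH). Every group but the last has relative area at least $(1-\varepsilon)^2-\varepsilon^2=1-2\varepsilon$.

Take a basic optimal fractional packing of the types. It has weight at most $(\rho+\varepsilon)m$ and at most $G$ nonzero weights. Scale it by $q/(1-2\varepsilon)$ and round the weights up. The resulting bins hold at least $qn_\tau/(1-2\varepsilon)$ rectangles of each type $\tau$. Give every further rectangle its own bin. Finally, (NFDH) packs the items discarded in Lemma 6 into $O(\varepsilon)m+3$ bins. ∎

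## 6. The algorithm: proof of Theorem 1

The boxes and classes are used only in the analysis. The algorithm is as follows.

1. Set $S_0=I$.
2. While $S_j\ne\varnothing$, use (LP) to compute a solution $x$ for $S_j$, of value $z_j$. Draw one configuration $C$ with probability $x_C/z_j$, pack it in a new bin, and set $S_{j+1}=S_j\setminus C$.
3. For each $j$, complete the first $j$ bins by packing $S_j$ with (NFDH). Return the best of these packings.

There are at most $|I|$ iterations, so the running time is polynomial. Whenever $S_j\ne\varnothing$, we have $z_j\ge1$ and $z_j\ge\operatorname{area}(S_j)$. In particular, the $j$-th candidate uses at most $j+4z_j+3$ bins.

Assume $\eta\le\frac12$, and apply Proposition 7 with $\varepsilon=\eta^2$ and either choice of $(\rho,G)$. Define
$$q_0=1,\qquad q_{j+1}=q_j\Big(1-\frac1{z_j}\Big),\qquad D_{\tau,j}=\lambda_\tau(S_j)-q_jn_\tau.$$
Freeze these quantities once $S_j$ is empty.

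**Deviations are small.** Given the past, each item of $S_j$ is packed with probability at least $1/z_j$. So the conditional expectation of $D_{\tau,j+1}$ is at most $(1-1/z_j)D_{\tau,j}\le(D_{\tau,j})_+$.

Since $0\le\lambda_\tau(C)\le k$, we get $D_{\tau,j+1}\le(D_{\tau,j})_++\xi$, where $\xi$ has conditional mean zero and $|\xi|\le k$. Hence
$$\mathbb E\,(D_{\tau,j+1})_+^2\le\mathbb E\,(D_{\tau,j})_+^2+k^2.$$
As $D_{\tau,0}\le0$, it follows that $\mathbb E\,(D_{\tau,j})_+\le k\sqrt j$.

Put $T=\lceil(1+\eta)(1+\ln\rho+\eta)m\rceil=O(m)$. By (LP), Proposition 7 and $\mathrm{OPT}(S_j)\le m$,
$$z_j\le(1+\eta)\big(m\min\{1,\rho q_j\}+\Delta_j\big), \tag{5}$$
where $\Delta_j=O(\eta^2)m+2\sum_\tau(D_{\tau,j})_++O_\eta(G)$ is nonnegative. For $j<T$,
$$\mathbb E\,\Delta_j\le O(\eta^2)m+2Gk\sqrt T+O_\eta(G)\le O(\eta^2)m+O_\eta(G^2). \tag{6}$$

**The LP value becomes small.** Let $\Phi(q)=\int_0^q\min\{1/u,\rho\}\,du$. This function is nonnegative and concave, and $\Phi(1)=1+\ln\rho$.

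If $S_T$ is empty, the algorithm uses at most $T$ bins. Otherwise, concavity and (5) give, for every $j<T$,
$$m\big(\Phi(q_j)-\Phi(q_{j+1})\big)\ge\frac{m\min\{1,\rho q_j\}}{z_j}\ge\frac1{1+\eta}-\frac{\Delta_j}{z_j}.$$
Summing over $j<T$ yields
$$\sum_{j<T}\frac{\Delta_j}{z_j}\ge\frac T{1+\eta}-(1+\ln\rho)m\ge\eta m.$$
Therefore $\min_{j<T}z_j\le\frac1{\eta m}\sum_{j<T}\Delta_j$.

In either case, the algorithm uses at most
$$T+3+\frac4{\eta m}\sum_{j<T}\Delta_j$$
bins. By (6), the expectation of this quantity is at most
$$\big(1+\ln\rho+O(\eta)\big)m+O_\eta(G^2).$$
After rescaling $\eta$, the two choices of $(\rho,G)$ give parts (a) and (b) of Theorem 1. ∎
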